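\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}

\title{Equivalences of a Phantom on a Rational Surface}
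\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Krah's exceptional collection on a blowup of $\PP^2$ in $10$ points has a phantom as its orthogonal. We determine all exact equivalences between these phantoms, for all configurations of distinct points for which the collection is exceptional. Each one is uniquely a composite of a projective transformation, a power of the Serre functor, and a shift. Hence the triangulated category determines the points, and for general points its group of autoequivalences is $\mathbf{Z}^2$. We also prove a Torelli theorem for a larger class of phantoms on surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nonzero admissible subcategory $\cA$ of the derived category $D^b(X)$ of a smooth projective variety is called a \emph{phantom} when $K_0(\cA)=0$. The earliest examples live on varieties of general type \cite{GO,BBKS}. Krah \cite{Krah} found one on the blowup $X$ of $\PP^2$ in $10$ general points, orthogonal to $13$ line bundles, and more examples on rational surfaces have followed \cite{KKL,MXY1,MXY2}.

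One would like to know how much of $X$ this phantom remembers. Krah showed that his collection has height $4$, so by \cite{Kuz} the phantom and $X$ have the same second Hochschild cohomology. Mattoo \cite[Section 4.3]{Mattoo} proved that the \emph{embedding} of the phantom in $D^b(X)$ determines the blowdown $X\to\PP^2$, and raised the problem of working with the triangulated structure alone. Whether the phantom determines ten very general points is asked in \cite[Problem 22]{JS}.

We describe all the equivalences, with no embedding, no dg enhancement, and no generality assumption. Call a set of $10$ distinct points \emph{exceptional} if Krah's line bundles form an exceptional collection on its blowup $X$. Write $\cA_X$ for the orthogonal and $\mathbb{S}$ for its Serre functor.

\begin{theorem}[Theorem \ref{main}]\label{intro-main}
Let $X$ and $X'$ be the blowups of two exceptional configurations. Every $\mathbf{C}$-linear exact equivalence $\cA_X\to\cA_{X'}$ is isomorphic to $f_*\circ\mathbb{S}^m[s]$, for unique integers $m,s$ and a unique isomorphism $f\colon X\to X'$ induced by an element of $\mathrm{PGL}_3$. There is no $\mathbf{C}$-linear exact anti-equivalence between $\cA_X$ and $\cA_{X'}$.
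\end{theorem}

In particular $\cA_X$ determines the configuration up to projective equivalence. Its group of autoequivalences is $\mathbf{Z}^2\times G$, where $G\subset\mathrm{PGL}_3$ is the finite stabilizer of the configuration.

We work throughout with the functor $T=\mathbb{S}^{-1}[2]$. In Section \ref{prelim} we arrange the objects $T^jA\otimes\omega_X^j$ in a chain whose cones are built from twists of the line bundles. The chain is controlled by the vanishing of forward morphisms between these twists. Vanishing of this kind underlies Kuznetsov's height \cite{Kuz}, Mattoo's computations, and the t-structures of Kuznetsov--Liu--Perry \cite{KLP}. The chain is analogous to a construction of Crawley-Boevey and Kerner for wild hereditary algebras \cite{CBK}.

In Section \ref{rigid} we characterize some objects of the phantom intrinsically. They are projections $W_1,\dots,W_{13}$ of a dual exceptional collection.

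\begin{theorem}[Theorem \ref{classification}]
Suppose that no plane curve of degree $41$ has multiplicity at least $13$ at all ten points. Then $A\in\cA_X$ satisfies $\Hom(A,T^kA[p])=0$ for all $p\le1$ and all $k\gg0$ if and only if a shift of $A$ is a direct sum of objects $T^jW_a$.
\end{theorem}

Theorem \ref{classification} also covers the remaining configurations, where there are two such families. In Section \ref{lifting} we show that exact equivalences of our phantoms lift to dg enhancements, adapting arguments of Orlov \cite{Orl97}, Canonaco--Stellari \cite{CS} and Lunts--Orlov \cite{LO}.

In Section \ref{equivalences} we extend equivalences to the derived categories of the surfaces. The plan of classifying special objects and then extending is due to Li--Nuer--Stellari--Zhao \cite{LNSZ}, who carried it out for Enriques surfaces using spherical objects. Apart from one matrix computation and the final identification of $f$, our argument is general.

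\begin{theorem}[Theorem \ref{general}]
Let $X$ and $X'$ be smooth projective surfaces with $K^2<0$. Suppose each carries a phantom orthogonal to an exceptional collection of line bundles $\cL_a$ such that, for $k\ge0$, we have $\Hom(\cL_a\otimes\omega^k,\cL_b)=0$ unless $k=0$ and $a=b$. If the two phantoms are equivalent, then $X\cong X'$.
\end{theorem}

For very general points this applies to the $11$-point phantom of \cite{KKL,MXY1} and to the infinite series of \cite{MXY2}; see Remark \ref{examples}.

\section{Preliminaries}\label{prelim}

Varieties and functors are over $\mathbf{C}$. We write $K$ and $\omega$ for the canonical class and bundle, and $\Hom^p(A,B)=\Hom(A,B[p])$. The symbols $D^{\le q}$, $D^{\ge q}$, $\tau$ and $\cH^q$ refer to the standard t-structure.

\subsection{Krah's Phantom}

Let $\pi\colon X\to\PP^2$ be the blowup of distinct points $x_1,\dots,x_{10}$, with hyperplane class $H$ and exceptional curves $E_i$. Put $D_i=2K-E_i$ and $F=6K-H$. Then
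\[
K^2=-1,\quad F^2=1,\quad F\cdot K=-3,\quad F\cdot D_i=0,\quad K\cdot D_i=-1.
\]
The configuration is \emph{exceptional} if
\begin{equation}\label{krah}
\cO(-2F),\ \cO(-F),\ \cO(-D_1),\dots,\cO(-D_{10}),\ \cO
\end{equation}
is an exceptional collection. General configurations are exceptional \cite[Theorem 1.1]{Krah}. Let $\cA_X$ be the right orthogonal of \eqref{krah}. Since $K_0(X)\cong\mathbf{Z}^{13}$, we have $K_0(\cA_X)=0$. This is the convention of \cite{Mattoo}. Krah uses the dual line bundles, and $A\mapsto A^\vee\otimes\omega$ identifies his category with the opposite of ours. So Theorem \ref{intro-main} holds in either convention, and it shows that the two conventions never give equivalent categories.

It is convenient to move the first bundle to the end. Put
\[
\Gamma=-2F-K=2H-13K=41H-13\textstyle\sum E_i,
\]
and let $\cL_a=\cO(L_a)$, where
\begin{equation}\label{rotated}
(L_1,\dots,L_{13})=(-F,\,-D_1,\dots,-D_{10},\,0,\,\Gamma).
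\end{equation}
This is again an exceptional collection. Left mutation through $\cO(-2F)$ is an equivalence from its right orthogonal to $\cA_X$, and it commutes with the functors $f_*$ of Theorem \ref{intro-main}. We identify the two categories.

\subsection{Linear Systems}

\begin{lemma}\label{adjoint}
If $D$ is an effective divisor on a rational surface and $|K+D|=\emptyset$, then every irreducible component $Z$ of $D$ is a smooth rational curve.
\end{lemma}
\begin{proof}
We have $h^1(\cO_Z)=h^0(K+Z)=0$.
\end{proof}

\begin{proposition}\label{systems}
For every exceptional configuration the following hold.
\begin{enumerate}
\item[(a)] $|mK|=\emptyset$ for $m\ne0$.
\item[(b)] For $k\ge0$, the system $|L_b-L_a-kK|$ is empty unless $k=0$ and either $a=b$ or $(a,b)=(12,13)$.
\item[(c)] If $|\Gamma|\ne\emptyset$, it consists of a smooth rational curve $C$, with $C^2=-9$, $K\cdot C=7$, and $L_a\cdot C=-1$ for $a\le11$.
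\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $D$ is effective, $|K+D|=\emptyset$ and $F\cdot D>0$. We claim that $D$ has a smooth rational component $Z$ with $|Z-\Gamma|\ne\emptyset$. Take a component with $F\cdot Z>0$. It is smooth and rational by Lemma \ref{adjoint}, so $H^1(\cO_Z(-2F))\ne0$. Since $H^1(\cO(-2F))=0$, we get $H^2(\cO(-2F-Z))\ne0$, and the claim follows by Serre duality.

(a) Positive multiples of $K$ are not effective. Neither is $-K$, because $-F=H-6K$ is not. Let $m\ge2$ be minimal with $|-mK|\neq\emptyset$. By the claim, $-mK-\Gamma=-(m-13)K-2H$ is effective. So $-(m-13)K$ is effective and nonzero, contradicting minimality.

(b), (c) By (a) we may assume $a\ne b$. Consider the table
\[
\begin{array}{c|cccccc}
N&E_i-E_j&E_i&H-E_i&H&2H-E_i&2H\\ \hline
m_N&0&2&4&6&10&12\\
N-m_NK&D_j-D_i&-D_i&D_i-F&-F&D_i-2F&-2F
\end{array}
\]
The classes in the last row are not effective, by exceptionality, and meet $F$ in degree at least $-2$. Each class in (b) is either $N-mK$ with $N$ in the table and $m\ge m_N$, or $-N-mK$ with $N$ nonzero and effective. The second kind is not effective, by (a).

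Fix $N$, and let $m>m_N$ be minimal such that there is a divisor $D\in|N-mK|$. Then $F\cdot D\ge1$, and the claim gives a component $Z$. The relation
\[
-(m-13)K\sim(2H-N)+(D-Z)+(Z-\Gamma)
\]
has three effective classes on the right. By (a) they all vanish. Thus $N=2H$, $m=13$, and $D=Z=:C$ is a smooth rational curve in $|\Gamma|$. Its intersection numbers are as stated. Finally $C\cdot(C-kK)<0$ for $k\ge0$, so a member of $|C-kK|$ contains $C$. By (a) this forces $k=0$.
\end{proof}

\subsection{The Complement of the Phantom}

We isolate what will be used. The following condition is symmetric in $\cB$ and its derived dual $\cB^\vee$.

\begin{condition}\label{cond}
$X$ is a smooth projective surface with $K^2<0$. The category $\cB\subset D^b(X)$ is generated by an exceptional collection of line bundles $\cL_1,\dots,\cL_n$, and $\cA=\cB^\perp$ has $K_0(\cA)=0$. Also $\cB$ is generated by sheaves $\cS_1,\dots,\cS_n$ with
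\begin{equation}\label{forward}
\Hom(\cS_a\otimes\omega^k,\cS_b)=0\quad\text{for $k\ge0$, unless $k=0$ and $a=b$,}
\end{equation}
and $\cB^\vee$ is generated by sheaves $\cR_1,\dots,\cR_n$ with the same property. One of the following holds.
\begin{itemize}
\item \emph{Ordinary case}: $\cS_a=\cL_a$ and $\cR_a=\cL_a^\vee$.
\item \emph{Special case}: there is a smooth rational curve $C$ with $C^2\le-3$ such that, in each of the two lists, one sheaf is a line bundle on $C$ and the others are line bundles on $X$.
\end{itemize}
\end{condition}

\begin{corollary}\label{krah-cond}
For every exceptional configuration, \eqref{rotated} satisfies Condition \ref{cond}.
\end{corollary}
\begin{proof}
If $|\Gamma|=\emptyset$, we are in the ordinary case by Proposition \ref{systems}. Otherwise take $\cS_{13}=\cO_C(C)$ and $\cR_{12}=\cO_C$, and keep the other $\cS_a=\cL_a$ and $\cR_a=\cL_a^\vee$. Proposition \ref{systems} gives \eqref{forward} between line bundles. On $C$, the line bundles in the first list have degree at least $-1>-9$, those in the second have positive degree, and $\omega$ has degree $7$. This gives the remaining cases.
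\end{proof}

From now on we assume Condition \ref{cond}. Put $\cB_j=\cB\otimes\omega^j$, and let $\cB_j^{\le q}$ and $\cB_j^{\ge q}$ be its intersections with $D^{\le q}$ and $D^{\ge q}$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] The sheaves in $\cB$ form an exact abelian subcategory of $\mathrm{Coh}(X)$ of finite length, with simple objects $\cS_a$. A complex lies in $\cB$ if and only if its cohomology sheaves do.
\item[(b)] An object $B\in\cB$ lies in $D^{\ge q}$ if and only if all $\Hom^*(\cS_a,B)$ live in degrees $\ge q$. It lies in $D^{\le q}$ if and only if all $\Hom^*(B,\cS_a)$ live in degrees $\ge-q$.
\item[(c)] If $k>j$, then $\Hom^*(\cB_k^{\le p},\cB_j^{\ge q})$ lives in degrees $\ge q-p+1$.
\item[(d)] If $M$ is a coherent sheaf and $\chi(M\otimes\cL_a^{-1}\otimes\omega^k)=0$ for some $k$ and all $a$, then $M=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\cS_a$ have scalar endomorphisms and no maps between them. So their extension closure is an exact abelian subcategory in which they are the simple objects \cite[Section 1.2]{Ringel}. The complexes with cohomology in it form the triangulated category generated by the $\cS_a$. This proves (a). Parts (b) and (c) follow by looking at the extreme cohomology sheaves and using \eqref{forward}. In (d), the classes of the $\cL_a\otimes\omega^{-k}$ generate $K_0(X)$, so the Hilbert polynomial of $M$ vanishes.
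\end{proof}

\subsection{The Serre Chain}

By Serre duality $D^b(X)=\langle\cA,\cB_0\rangle=\langle\cB_1,\cA\rangle$. Let $i^*$ and $i^!$ be the left and right adjoints of the inclusion of $\cA$. Then
\[
T:=\mathbb{S}^{-1}[2]=i^*(-\otimes\omega^{-1}).
\]
For $A\in\cA$ and $j\in\mathbf{Z}$, put $A_j=T^jA\otimes\omega^j$. This object lies in $\cB_j^\perp={}^\perp\cB_{j+1}$. The unit of adjunction gives triangles
\[
A_{j-1}\to A_j\to B_j,\qquad B_j\in\cB_j.
\]
Each is a decomposition triangle for either of its first two terms, so any one $A_j$ determines the chain. Write $B_{(j,k]}$ for the cone of $A_j\to A_k$.

The functor $A\mapsto A^\dagger:=(A_{-1})^\vee$ is an anti-equivalence from $\cA$ to $(\cB^\vee)^\perp$. Dualizing the triangles shows that the chain of $A^\dagger$ has terms and cones
\begin{equation}\label{dual-chain}
A^\dagger_j=(A_{-j-1})^\vee,\qquad B_j^\dagger=(B_{-j})^\vee[1].
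\end{equation}

\begin{lemma}\label{chain}
Let $\alpha$, $\beta$ and $d\ge0$ be integers, and let $\cS$ range over the sheaves in $\cB$.
\begin{enumerate}
\item[(a)] $\cH^q(B_{(j,k]})$ has an increasing filtration with quotients $\cH^q(B_{j+1}),\dots,\cH^q(B_k)$.
\item[(b)] $B_j\in D^{\ge\beta}$ for all $j>d$ if and only if $\Hom^*(\cS\otimes\omega^k,A_d)$ lives in degrees $\ge\beta+1$ for all $\cS$ and all $k>d$.
\item[(c)] If $B_j\in D^{\le\alpha}$ for all $j\le-d$, then $\Hom^*(A_{-d},\cS\otimes\omega^k)$ lives in degrees $\ge-\alpha$ for all $k\le-d$.
\item[(d)] If the bounds on $B_j$ in (b) and (c) both hold, then for $k\ge2d$ and $p\le\beta-\alpha$ there is an injection
\[
\Hom^p(A_{-d}\otimes\omega^k,A_d)\hookrightarrow\Hom^p(A,T^kA).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Induct on $k$, using the triangle $B_{(j,k-1]}\to B_{(j,k]}\to B_k$. The connecting maps $\cH^q(B_k)\to\cH^{q+1}(B_{(j,k-1]})$ vanish by Lemma \ref{basic}(c).

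(b) Suppose $B_j\in D^{\ge\beta}$ for $d<j<k$. Then $\Hom^*(\cS\otimes\omega^k,B_{(d,k-1]})$ lives in degrees $\ge\beta+1$. So for $p\le\beta$,
\[
\Hom^p(\cS\otimes\omega^k,A_d)=\Hom^p(\cS\otimes\omega^k,A_{k-1})=\Hom^{p-1}(\cS\otimes\omega^k,B_k).
\]
Both implications follow from Lemma \ref{basic}(b), the converse by induction on $k$.

(c) Use the triangle $A_k\to A_{-d}\to B_{(k,-d]}$ and the equality $\Hom^*(A_k,\cS\otimes\omega^k)=\Hom^*(B_k,\cS\otimes\omega^k)$. Both $B_k$ and $B_{(k,-d]}$ lie in $D^{\le\alpha}$.

(d) The target is $\Hom^p(T^{-d}A,T^{k-d}A)=\Hom^p(A_{-d}\otimes\omega^k,A_{k-d})$. For $d<j\le k-d$, part (c) shows that $\Hom^*(A_{-d}\otimes\omega^k,B_j)$ lives in degrees $\ge\beta-\alpha$. Hence $A_d\to A_{k-d}$ induces an injection in degree $p$.
\end{proof}

Define
\[
\alpha(A)=\inf\{q: B_j\in D^{\le q}\text{ for }j\ll0\},\qquad
\beta(A)=\sup\{q: B_j\in D^{\ge q}\text{ for }j\gg0\}.
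\]
Lemma \ref{chain}(b) with $d=0$ gives $\beta(A)>-\infty$. Applying this to $A^\dagger$ gives $\alpha(A)<\infty$.

\section{Asymptotically Rigid Objects}\label{rigid}

\begin{definition}
An object $A\in\cA$ is \emph{asymptotically rigid} if there is a $k_0$ such that $\Hom^p(A,T^kA)=0$ for all $p\le1$ and $k\ge k_0$.
\end{definition}

This property passes to shifts and summands. It is preserved by exact equivalences, which commute with $T$, and by anti-equivalences, which exchange $T$ and $T^{-1}$.

\subsection{Construction}

Call $J\in\cB$ \emph{injective} if every $\Hom^*(\cS_a,J)$ is concentrated in degree $0$. Such an object lies in $D^{\ge0}$.

\begin{lemma}\label{injectives}
There are exactly $n$ indecomposable injectives $I_1,\dots,I_n$, and they generate $\cB$ as a thick subcategory. For $B\in\cB$, the dimension of $\Hom^p(B,I_a)$ is the multiplicity of $\cS_a$ in $\cH^{-p}(B)$. In particular $\Hom^p(I_a,I_b)=0$ for $p>0$.
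\end{lemma}
\begin{proof}
If $J$ is injective, then $\Hom(B,J)=\Hom(\cH^0B,\cH^0J)$ for $B\in\cB$, and $\cH^0J$ is injective among the sheaves in $\cB$. Let $h$ be ample and $N\gg0$. Every $\Hom^*(\cS_a,\cO(-Nh)[2])$ is nonzero and concentrated in degree $0$. The right adjoint of $\cB\subset D^b(X)$ therefore takes $\cO(-Nh)[2]$ to an injective $J$ such that the socle of $\cH^0J$ contains every $\cS_a$. Splitting idempotents gives objects $I_a$ with $\cH^0I_a$ the injective hull of $\cS_a$. This proves everything except generation.

Any $B\in\cB^{\ge0}$ has a map to an injective with cone in $\cB^{\ge0}$. After $r$ steps we obtain a map $B'[-r]\to B$ with $B'\in\cB^{\ge0}$, whose cone is built from injectives. For large $r$ this map is zero, as $X$ is smooth. So $B$ is a summand of the cone.
\end{proof}

In the ordinary case the $I_a$ form the dual exceptional collection. Put $W_a=i^!I_a$.

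\begin{proposition}\label{W}
\begin{enumerate}
\item[(a)] $i^!\colon\Hom^p(I_a,I_b)\to\Hom^p(W_a,W_b)$ is bijective for $p\le1$.
\item[(b)] $\Hom^p(W_a,T^kW_b)=0$ for $p\le1$ and $k\ge1$.
\item[(c)] For $k\ge1$, the lowest nonzero cohomology sheaf of $T^kW_b$ is in degree $0$.
\end{enumerate}
In particular the objects $T^jW_a$ are indecomposable and pairwise non-isomorphic.
\end{proposition}
\begin{proof}
There is a triangle $W_a\to I_a\to\tilde I_a$ with $\tilde I_a\in\cB_1$. Since
\[
\Hom^p(\tilde I_a,\cS_b\otimes\omega)=\Hom^p(I_a,\cS_b\otimes\omega)=\Hom^{2-p}(\cS_b,I_a)^\vee,
\]
we have $\tilde I_a\in\cB_1^{\le-2}$. So $\Hom^*(\tilde I_a,I_b)$ lives in degrees $\ge3$. As $\Hom^*(W_a,W_b)=\Hom^*(W_a,I_b)$, this proves (a).

Let $Z_0=I_b$, and let $Z_k$ be the left mutation of $Z_{k-1}$ through $\cB_k$. Since $\tilde I_b\in\cB_1$, we have $Z_k=T^kW_b\otimes\omega^k$ for $k\ge1$. We claim that the cone of $Z_{k-1}\to Z_k$ lies in $\cB_k^{\ge0}$. By induction $Z_{k-1}$ is an iterated extension of objects of $\cB_j^{\ge0}$ with $j<k$. So $\Hom^*(\cS_a\otimes\omega^k,Z_{k-1})$ lives in degrees $\ge1$, and Lemma \ref{basic}(b) gives the claim.

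Thus $Z_k\in D^{\ge0}$ and $\cH^0I_b\subset\cH^0Z_k$, which proves (c). Finally $Z_k\in\cB_k^\perp$ for $k\geq1$, so
\[
\Hom^p(W_a,T^kW_b)=\Hom^p(W_a\otimes\omega^k,Z_k)=\Hom^{p+1}(\tilde I_a\otimes\omega^k,Z_k).
\]
This vanishes for $p\le1$ by Lemma \ref{basic}(c).
\end{proof}

The same construction applies to $\cB^\vee$. Let $V_1,\dots,V_n\in\cA$ be the objects such that the $V_a^\dagger$ are its output. They also satisfy Proposition \ref{W}(b), and $\Hom^1(V_a,V_b)=0$.

\subsection{Classification}

For $G\in D^b(X)$, the only differentials in the hypercohomology spectral sequence are the maps $H^0(\cH^qG)\to H^2(\cH^{q-1}G)$. In particular
\begin{equation}\label{ss}
H^{q+1}(X,G)=0\quad\Longrightarrow\quad H^1(X,\cH^qG)=0.
\end{equation}
We will combine this with the next lemma, which is where $K^2<0$ is used.

\begin{lemma}\label{H1}
Let $M$ be a coherent sheaf. If $H^1(M\otimes\omega^k)=0$ for infinitely many $k\in\mathbf{Z}$, then $M$ is torsion. If this holds for all $k\ll0$, then moreover $K\cdot Z\le0$ for every irreducible curve $Z$ in the support of $M$.
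\end{lemma}
\begin{proof}
If $M$ has positive rank, then $\chi(M\otimes\omega^k)\to-\infty$ as $|k|\to\infty$. If $M$ is torsion, then $H^1(M\otimes\omega^k)$ surjects onto $H^1(M|_Z\otimes\omega^k)$. The latter is nonzero for $k\ll0$ when $K\cdot Z>0$.
\end{proof}

Let $\eta$ be the generic point of $X$ in the ordinary case and of $C$ in the special case. Then $\cO_\eta$ is a field or a discrete valuation ring. Since $K\cdot C>0$, a sheaf with $H^1(M\otimes\omega^k)=0$ for $k\ll0$ has $M_\eta=0$.

\begin{lemma}\label{gap}
Let $A$ be asymptotically rigid. Then $\beta(A)-\alpha(A)\ge2$, or we are in the special case and $\beta(A^\dagger)-\alpha(A^\dagger)\ge2$.
\end{lemma}
\begin{proof}
Write $\alpha=\alpha(A)$ and $\beta=\beta(A)$, and suppose $\beta-\alpha\le1$. Then both are finite. We first show that
\begin{equation}\label{nonzero}
\cH^{\alpha+1}(A_{-e})_\eta\ne0\quad\text{and}\quad\cH^\beta(A_e)_\eta\ne0\qquad\text{for }e\gg0.
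\end{equation}
Let $\mu(M)$ be the minimal number of generators of $M_\eta$. We claim that $\mu(\cH^\beta B_{(d,e]})\to\infty$ as $e\to\infty$, for a fixed large $d$. Infinitely many of the sheaves $\cH^\beta B_j$ with $j>0$ are nonzero. If infinitely many have positive rank, the claim follows from Lemma \ref{chain}(a).

Otherwise we are in the special case. For large $d$, the sheaf $\cH^\beta B_{(d,e]}$ has an increasing filtration with quotients $\cS\otimes\omega^j$, where $\cS$ is the torsion generator and $j$ is nondecreasing. Any sheaf $M$ with such a filtration is an $\cO_C$-module. Indeed, let $M'$ be the last proper step, an $\cO_C$-module by induction. The map $M(-C)\to M$ factors through a map $\cS\otimes\omega^j(-C)\to M'$, whose source has larger degree on $C$ than every quotient in the filtration of $M'$. So the map is zero. Thus $\mu$ equals the length of the filtration, and the claim follows.

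In the same way $\mu(\cH^\alpha B_{(-e,-d]})\to\infty$. Over $\cO_\eta$, an exact sequence $M_1\to M_2\to M_3$ gives $\mu(M_2)\le\mu(M_1)+\mu(M_3)$. So \eqref{nonzero} follows from
\[
\cH^\beta A_e\to\cH^\beta B_{(d,e]}\to\cH^{\beta+1}A_d,\qquad
\cH^\alpha A_{-d}\to\cH^\alpha B_{(-e,-d]}\to\cH^{\alpha+1}A_{-e}.
\]

Fix a large $e$. Lemma \ref{chain}(d) gives $H^{\beta-\alpha}(X,A_{-e}^\vee\otimes A_e\otimes\omega^{-k})=0$ for $k\gg0$. By \eqref{ss} and Lemma \ref{H1}, the sheaf $\cH^{\beta-\alpha-1}(A_{-e}^\vee\otimes A_e)$ vanishes at $\eta$. Complexes over $\cO_\eta$ are sums of their shifted cohomology modules, so
\[
\Hom_{\cO_\eta}\big(\cH^{\alpha+1}(A_{-e})_\eta,\ \cH^\beta(A_e)_\eta\big)=0.
\]
In the ordinary case this contradicts \eqref{nonzero}. In the special case it shows that the first module is torsion and the second is free.

Suppose now that also $\beta(A^\dagger)-\alpha(A^\dagger)\le1$, and put $q=\alpha(A^\dagger)+1$. By what we just proved for $A^\dagger$, and by \eqref{dual-chain}, $\cH^q(A_e^\vee)_\eta$ is a nonzero torsion module for $e\gg0$. Here $q$ is the limit superior, as $j\to\infty$, of the top degree of $B_j^\vee$. The derived dual of a sheaf in $\cB_j$ lives in degrees $0$ and $1$, so $q\in\{-\beta,1-\beta\}$. But $\cH^\beta(A_e)_\eta$ is free and nonzero. Hence $\cH^{-\beta}(A_e^\vee)_\eta$ has positive rank and $\cH^{1-\beta}(A_e^\vee)_\eta$ is torsion-free. This is a contradiction.
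\end{proof}

\begin{lemma}\label{separate}
Let $A$ be asymptotically rigid, with $\alpha(A)\le-2$ and $\beta(A)\ge0$. Then $A_{-d}\in D^{\le-1}$ and $A_d\in D^{\ge0}$ for all $d\gg0$.
\end{lemma}
\begin{proof}
Take $d$ so large that Lemma \ref{chain} applies with $\alpha=-2$ and $\beta=0$. Let $\cL$ be any of the $\cL_a$, and let $k\gg0$. Parts (b) and (c) of that lemma and Serre duality give
\[
H^{\le0}(X,A_d\otimes\cL^{-1}\otimes\omega^{-k})=0,\qquad H^{\ge1}(X,A_{-d}\otimes\cL^{-1}\otimes\omega^{k})=0.
\]
By \eqref{ss} and Lemma \ref{H1}, the sheaves $\cH^qA_d$ with $q\le-1$ are torsion, so their twists have neither $H^1$ nor $H^2$. The spectral sequence then shows that the twists of $\cH^qA_d$ have no $H^0$ for $q\le0$. By Lemma \ref{basic}(d), $A_d\in D^{\ge0}$.

Likewise the $\cH^qA_{-d}$ with $q\ge0$ are torsion and their twists have no $H^1$. For $q\ge1$ the twists have no $H^0$ either. So $A_{-d}\in D^{\le0}$. Put $M=\cH^0A_{-d}$ and $N=\cH^0A_d$. We have seen that $M$ is torsion and
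\[
H^1(M\otimes\cL^{-1}\otimes\omega^k)=0,\qquad H^0(N\otimes\cL^{-1}\otimes\omega^{-k})=0.
\]
It remains to prove $M=0$.

Let $G$ be the image of $M\to N$. It inherits both vanishings. Lemma \ref{chain}(d) with $p=1$ and \eqref{ss} give $H^1(\sHom(M,N)\otimes\omega^{-k})=0$. The support of $G$ lies in that of $\sHom(M,N)$, so $K\cdot c_1(G)\le0$ by Lemma \ref{H1}. Therefore
\[
0\le\chi(G\otimes\cL^{-1}\otimes\omega^k)=\chi(G\otimes\cL^{-1}\otimes\omega^{-k})+2k\,K\cdot c_1(G)\le0,
\]
and $G=0$ by Lemma \ref{basic}(d).

It follows that $M\cong\cH^{-1}B_{(-d,d]}$. In the ordinary case this sheaf is locally free, so $M=0$. In the special case, if $M\ne0$ then $\sHom(M,\cS)_\eta\ne0$ for the torsion generator $\cS$. But Lemma \ref{chain}(c) and \eqref{ss} give $H^1(\sHom(M,\cS)\otimes\omega^{-k})=0$ for $k\gg0$, contradicting Lemma \ref{H1}.
\end{proof}

\begin{theorem}\label{classification}
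In the ordinary case, $A\in\cA$ is asymptotically rigid if and only if a shift of $A$ is a direct sum of objects $T^jW_a$. In the special case, $A$ is asymptotically rigid if and only if a shift of $A$ is a direct sum of objects $T^jW_a$ or a direct sum of objects $T^jV_a$.
\end{theorem}
\begin{proof}
Such sums are asymptotically rigid by Proposition \ref{W}(b). For the converse, by Lemma \ref{gap} and duality it suffices to treat $A$ with $\alpha(A)\le-2$ and $\beta(A)\ge0$, and to show that it is a sum of objects $T^jW_a$. The hypotheses pass to summands, so assume $A$ is indecomposable.

By Lemma \ref{separate}, $\cH^{-1}B_{(-d,d]}=0$ for large $d$. So $\cH^{-1}B_j=0$ for all $j$, by Lemma \ref{chain}(a). There is also a least $j$ with $A_j\notin D^{\le-1}$. Applying a power of $T$, we may assume that it is $0$.

Put $J=\tau^{\ge0}A$ and $N=\tau^{\le-1}A$. Then $J\ne0$. Since $A_{-1}\in D^{\le-1}$, we have $J\cong\tau^{\ge0}B_0\in\cB$. Moreover $\Hom^*(\cS_a,J)=\Hom^*(\cS_a,N[1])$. The left side lives in degrees $\ge0$, and the right side in degrees $\le0$ because $X$ is a surface. So $J$ is injective.

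We claim that the connecting map $J\to N[1]$ factors through an object of $\cB_1$. Truncating $B_1\to A[1]$ gives a map $\tau^{\le-2}B_1\to N[1]$. Its cone $Q$ lies in $D^{\le-2}$, and for large $d$
\[
\cH^{-2}Q=\operatorname{coker}(\cH^{-2}B_1\to\cH^{-1}A)=\cH^{-1}A_1=\cH^{-2}B_{(1,d]}.
\]
Here we used $\cH^{-1}B_1=0$ and $A_d\in D^{\ge0}$. This sheaf is filtered by sheaves in $\cB_j$ with $j\ge2$. Hence
\[
\Hom(J,Q)^\vee=\Hom(Q,J\otimes\omega[2])=\Hom(\cH^{-2}Q,\cH^0J\otimes\omega)=0,
\]
so $J\to N[1]$ factors through $\tau^{\le-2}B_1$, as claimed.

Since $\Hom(\cA,\cB_1)=0$, the counit $i^!J\to J$ now lifts to a map $i^!J\to A$. By adjunction this is a section of the map $A\to i^!J$ induced by $A\to J$. Thus $i^!J$, a nonzero sum of objects $W_a$, is a summand of $A$. So $A\cong W_a$ for some $a$.
\end{proof}

\section{Lifting Exact Functors}\label{lifting}

We give admissible subcategories the dg enhancement induced from the standard one on $D^b(X)$.

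\begin{proposition}\label{lift}
Let $\cA'$ be an admissible subcategory of the derived category of a smooth projective variety. Every fully faithful exact functor $\Phi\colon\cA\to\cA'$ is isomorphic to one induced by a dg quasi-functor.
\end{proposition}
\begin{proof}
It suffices to lift $\Psi=\Phi\circ i^*\colon D^b(X)\to\cA'$. Fix a very ample $h$ and put $P_N=\cO(-Nh)$. Choose $N_0$ with $\Hom^{\le1}(\cS_a,P_N)=0$ for all $a$ and $N\ge N_0$. Let $\cP$ consist of the finite sums of these $P_N$. Let $\cD_0\supset\cP$ be the category of sheaves $G$ with $\Hom(\cS_a,G)=0$ for all $a$. It is closed under subsheaves and extensions.

By Lemma \ref{basic}(b), $i^*G\in D^{\ge0}$ for $G\in\cD_0$, and $\cH^0(i^*P)=P$ for $P\in\cP$. Consequently $\Psi$ is fully faithful on $\cP$, and
\begin{equation}\label{neg}
\Hom^{<0}(\Psi P,\Psi G)=0\qquad(P\in\cP,\ G\in\cD_0).
\end{equation}

\emph{Step 1: a quasi-functor agreeing with $\Psi$ on $\cP$.}
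The quotient of $K^b(\cP)$ by the acyclic complexes embeds fully faithfully in $D^b(X)$. Indeed, tensoring with a Koszul resolution of $\cO$ replaces the source of a morphism by a complex with arbitrarily negative terms, and then morphisms in $K^b$ and $D^b$ agree. Truncating a resolution far to the left shows that every $Z\in D^{\le0}$ is a summand of a bounded complex over $\cP$ in degrees $\le0$. So $D^b(X)$, with its enhancement, is the idempotent completion of the corresponding dg quotient.

Let $\mathscr{P}$ be the full dg subcategory of $\cA'$ on $\Psi(\cP)$. By \eqref{neg}, the first arrow in $\cP\leftarrow\tau^{\le0}\mathscr{P}\to\mathscr{P}$ is a quasi-equivalence. We get a quasi-functor on $\cP$, and hence on bounded complexes over $\cP$. Its value on $P^\bullet$ and the object $\Psi(P^\bullet)$ are convolutions of the same complex in $\cA'$. Convolutions are unique up to isomorphism when the terms have no negative Homs \cite[Section 1]{Orl97}. So the quasi-functor kills acyclic complexes. It therefore induces $\Psi'\colon D^b(X)\to\cA'$, with an isomorphism $\theta\colon\Psi'|_\cP\to\Psi|_\cP$.

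We now extend $\theta$. The description of $Z\in D^{\le0}$ as a summand gives
\begin{equation}\label{van}
\Hom^{<0}(\Psi'Z,\Psi G)=0\ \ (G\in\cD_0),\qquad\Hom(\Psi'Z,\Psi P_N)=0\ \ (N\gg0).
\end{equation}

\emph{Step 2: extension to $\cD_0$.}
For $G\in\cD_0$, the functor $\Hom(\Psi'(-),\Psi G)$ is left exact on coherent sheaves, by \eqref{van}. A surjection $p\colon P\to G$ with $P\in\cP$ extends to a presentation over $\cP$. So there is a unique $\theta_G$ with $\theta_G\Psi'(p)=\Psi(p)\theta_P$. Comparing with the surjections $P\oplus P'\to G$ shows that this identity holds for every map $P'\to G$ with $P'\in\cP$. Naturality can be checked after composing with $\Psi'(p)$, so it follows.

\emph{Step 3: extension to complexes.}
Let $\cD_m$ consist of the $Z\in D^{\ge0}\cap D^{\le m}$ with $\cH^0Z\in\cD_0$. Suppose $\theta$ is defined and natural on $\cD_{m-1}$, and let $Z\in\cD_m$. For $N\gg0$ choose a sum $P$ of copies of $P_N$ and a triangle
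\[
P[-m]\to Z\xrightarrow{v}Z'\to P[1-m]
\]
whose first map is surjective on $\cH^m$. The last two terms lie in $\cD_{m-1}$. Complete $(\theta_{Z'},\theta_{P[1-m]})$ to a morphism of triangles by a map $\theta_Z$. By \eqref{van}, it is the only map with $\Psi(v)\theta_Z=\theta_{Z'}\Psi'(v)$.

Any given $u\colon Z\to Y$ with $Y\in\cD_{m-1}$ factors through $v$ once $N$ is large, by Serre vanishing. In particular any two choices of $v$ factor through a third. So $\theta_Z$ is independent of choices, and $\Psi(u)\theta_Z=\theta_Y\Psi'(u)$ for all such $u$. Now let $w\colon Z_0\to Z$ be a map in $\cD_m$. Taking $u=vw$ shows that $\Psi(w)\theta_{Z_0}-\theta_Z\Psi'(w)$ factors through $\Psi P[-m]$. It vanishes by \eqref{van}, as $N$ may be taken large relative to $Z_0$. Thus $\theta$ extends uniquely from $\cD_0$ to $\bigcup_m\cD_m$.

For $G\in\cD_0$, the morphism of triangles defining $\theta_{G[-1]}$ shows that $\theta_{G[-1]}[1]$ has the defining property of $\theta_G$. By uniqueness of the extension, $\theta_{Z[-1]}[1]=\theta_Z$ on $\bigcup_m\cD_m$. So $\theta$ extends by shifts to a morphism of exact functors on $D^b(X)$. It is invertible on $\cP$, hence on the thick subcategory generated by $\cP$, which is $D^b(X)$.
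\end{proof}

\section{Equivalences of Phantoms}\label{equivalences}

Let $(X,\cB)$ and $(X',\cB')$ satisfy Condition \ref{cond}. Primes denote objects attached to the second pair.

\subsection{Extension to the surface}

\begin{lemma}\label{match}
Let $\Phi\colon\cA\to\cA'$ be an exact equivalence or anti-equivalence. Then $n=n'$, and after composing $\Phi$ with a shift there are integers $t_a$ with
\[
W_a\cong T^{t_a}U_a,
\]
where $(\Phi U_a)$ is a reordering of $(W'_a)$ or, only if $X'$ is in the special case, of $(V'_a)$. Moreover
\begin{equation}\label{order}
\Hom^{\le0}(W_a,W_b)\ne0\ \Rightarrow\ t_b\le t_a,\qquad\Hom^{\le0}(U_a,U_b)\ne0\ \Rightarrow\ t_a\le t_b.
\end{equation}
\end{lemma}
\begin{proof}
Apply Theorem \ref{classification} to $\Phi(\bigoplus W_a)$. The $W_a$ are indecomposable and lie in distinct $T$-orbits, so $n\le n'$. Symmetry gives equality. Both families satisfy Proposition \ref{W}(b), which gives \eqref{order}.
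\end{proof}

\begin{proposition}\label{extend}
Let $\Phi\colon\cA\to\cA'$ be an exact equivalence with $\Phi W_a\cong W'_{\sigma(a)}$ for a permutation $\sigma$. Then $\Phi$ is isomorphic to the restriction of an exact equivalence $\tilde\Phi\colon D^b(X)\to D^b(X')$ with $\tilde\Phi\cS_a\cong\cS'_{\sigma(a)}$.
\end{proposition}
\begin{proof}
By Proposition \ref{lift} we may regard $\Phi$ as a quasi-equivalence. We use the following gluing result \cite[Section 4]{KL}, \cite[Section 3]{Orl16}. A pretriangulated dg category with a semiorthogonal decomposition $\langle\cA,\cB\rangle$ is the gluing of its components along the bimodule $\mathrm{RHom}(A,B)$, and quasi-equivalences of components that identify the bimodules extend to the gluings. In our case the bimodule is the quasi-functor $i^!\colon\cB\to\cA$.

Let $\mathscr{I}$ and $\mathscr{W}$ be the full dg subcategories on the $I_a$ and on the $W_a$. By Lemma \ref{injectives}, $\cB=\mathrm{Perf}(\mathscr{I})$ and $\tau^{\le0}\mathscr{I}\simeq\mathscr{I}$. By Proposition \ref{W}(a), $i^!$ induces $\tau^{\le0}\mathscr{I}\simeq\tau^{\le0}\mathscr{W}$. Thus $i^!\colon\cB\to\cA$ is identified with the quasi-functor
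\[
\mathrm{Perf}(\tau^{\le0}\mathscr{W})\to\cA
\]
induced by $\tau^{\le0}\mathscr{W}\to\mathscr{W}\subset\cA$. This depends only on $\cA$ and the objects $W_a$. So $\Phi$ extends to an equivalence $\tilde\Phi$ with $\tilde\Phi I_a\cong I'_{\sigma(a)}$. The multiplicity formula of Lemma \ref{injectives} then gives $\tilde\Phi\cS_a\cong\cS'_{\sigma(a)}$.
\end{proof}

\subsection{Collections of line bundles}

In this subsection both pairs are in the ordinary case. Suppose $\cB=\langle\cB^-,\cB^+\rangle$, where the two parts are generated by complementary subsets of the $\cL_a$. Call $\hat\cB=\langle\cB^+,\cB^-\otimes\omega^{-1}\rangle$ a \emph{rotation} of $\cB$. It again satisfies Condition \ref{cond}; the one new instance of \eqref{forward} is $\Hom(\cB^-\otimes\omega^{-1},\cB^+)=0$, which holds by Serre duality. Left mutation through $\cB^-$ is an equivalence $\rho\colon\hat\cB^\perp\to\cA$.

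\begin{lemma}\label{rotation}
We have $\rho\hat W_b\cong W_b$ if $\cL_b\in\cB^+$, and $\rho\hat W_a\cong TW_a$ if $\cL_a\in\cB^-$.
\end{lemma}
\begin{proof}
Let $A=\rho\hat A$. Mutation through $\cB$ is mutation through $\cB^+$ followed by mutation through $\cB^-$. So the two chains interlace functorially:
\[
A_{-2}\to\hat A_{-1}\to A_{-1}\to\hat A_0\to A_0.
\]
The cones lie in $\cB^+\otimes\omega^{-1}$, $\cB^-\otimes\omega^{-1}$, $\cB^+$ and $\cB^-$. Call the middle two $B^-$ and $B^+$. Then
\begin{align*}
\Hom(A,W_b)&=\Hom(B^+,I_b),&\Hom(\hat A,\hat W_b)&=\Hom(B^+,\hat I_b),\\
\Hom(A,TW_a)&=\Hom(B^-,I_a\otimes\omega^{-1}),&\Hom(\hat A,\hat W_a)&=\Hom(B^-,\hat I_a).
\end{align*}
By uniqueness of dual exceptional collections, $I_b$ and $\hat I_b$ represent the same functor on $\cB^+$. The same holds for $I_a\otimes\omega^{-1}$ and $\hat I_a$ on $\cB^-\otimes\omega^{-1}$. Now apply Yoneda's lemma.
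\end{proof}

\begin{theorem}\label{general}
Let $\Phi\colon\cA\to\cA'$ be an exact equivalence, with both pairs in the ordinary case. After finitely many rotations of $\cB$ and composition with a shift and a power of $\mathbb{S}$, it extends to an equivalence $D^b(X)\to D^b(X')$ matching the two sets of line bundles. In particular $X\cong X'$.
\end{theorem}
\begin{proof}
Take $t_a$ as in Lemma \ref{match}, and suppose they are not all equal. Let $\cB^-$ be generated by the $\cL_a$ with $t_a$ minimal, and $\cB^+$ by the remaining $\cL_b$. For such $a$ and $b$, \eqref{order} and Proposition \ref{W}(a) give $\Hom^*(I_a,I_b)=0$. By Lemma \ref{injectives} these $I_a$ lie in $\cB^-$. They form its dual exceptional collection, so they generate it. Hence $\Hom^*(\cB^+,\cB^-)=0$, and we may rotate. By Lemma \ref{rotation} this raises the minimal $t_a$ by one and leaves the others unchanged.

After finitely many steps the $t_a$ are equal, and a power of $T$ makes them zero. Now apply Proposition \ref{extend}.

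Finally, $H^1(\cO_X)=0$ and $K^2<0$. So $X$ contains a $(-1)$-curve and is not a relatively minimal rational elliptic surface. Such a surface is isomorphic to each of its Fourier--Mukai partners \cite[Theorem 1.6]{Kaw}.
\end{proof}

\begin{remark}\label{examples}
Let $X$ be the blowup of $\PP^2$ in at least $10$ very general points. Then \eqref{forward} holds for line bundles $\cO(L_a)$ as soon as each $D=L_b-L_a$ with $a\ne b$ satisfies
\[
|D|=\emptyset,\qquad\chi(D)\ge0,\qquad D\ne K.
\]
To see this, recall that a negative rational curve on $X$ is a $(-1)$-curve \cite{dF}. By Lemma \ref{adjoint}, if $D'$ is effective and $K\cdot D'>0$, then $K+D'$ is effective. Descending on $k$ shows that $-kK$ is not effective for $k\ge1$, and that $D-kK$ is not effective for $k\ge0$ if $K\cdot D\ge0$. If $K\cdot D<0$, then $\chi(D)>\chi(-D)\ge0$, so $K-D$ is effective and nonzero. Then $D-kK$ is not effective, as their sum is a multiple of $K$.

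The three conditions hold for the collections of \cite[Theorem 1.1]{KKL} and \cite[Theorem 1.1]{MXY2}. There $K\cdot L_a$ is nonincreasing, which gives $\chi(D)\ge0$, and no difference equals $K$. Each forward difference has negative $H$-degree or is of the form $E_i-E_j$ or $H-E_1-E_2-E_j$.
\end{remark}

\subsection{The ten points}

We return to the collection \eqref{rotated}. For a family $(U_a)$ of objects, define its \emph{truncated Euler matrix} by
\[
g_{ab}=\sum_{p\le0}(-1)^p\dim\Hom^p(U_a,U_b).
\]
For $(W_a)$ it is $\chi(I_a,I_b)$, the inverse transpose of $\chi(\cS_a,\cS_b)$. By duality, for $(V_a)$ it is the inverse transpose of $\chi(\cR_a^\vee,\cR_b^\vee)$.

For $a<b$, Riemann--Roch gives $\chi(\cL_a,\cL_b)=K\cdot L_a-K\cdot L_b$. Let $u_a\in K_0(X)$ be the basis with $\chi(\cL_a,u_b)=\delta_{ab}$. Group the indices as $1$; $2,\dots,11$; $12$; $13$. With $\mathbf{1}$ the identity matrix of size $10$ and all other blocks constant,
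\[
\chi(\cL_a,\cL_b)=\begin{pmatrix}1&2&3&-4\\0&\mathbf{1}&1&-6\\0&0&1&-7\\0&0&0&1\end{pmatrix},\qquad
\chi(u_a,u_b)=\begin{pmatrix}1&0&0&0\\-2&\mathbf{1}&0&0\\17&-1&1&0\\3&-1&7&1\end{pmatrix}.
\]
In the special case $[\cS_{13}]=[\cL_{13}]-[\cL_{12}]=-[\cR_{12}^\vee]$. So each truncated Euler matrix that we need is the Gram matrix of $u_1,\dots,u_{11}$ and two more vectors:
\begin{equation}\label{table}
\begin{array}{l|c|c}
\text{family}&\text{last two vectors}&\text{first column}\\ \hline
W,\ \text{ordinary}&u_{12},\ u_{13}&1,-2,\dots,-2,17,3\\
W,\ \text{special}&u_{12}+u_{13},\ u_{13}&1,-2,\dots,-2,20,3\\
V,\ \text{special}&u_{12},\ u_{12}+u_{13}&1,-2,\dots,-2,17,20
\end{array}
\end{equation}
In each of the three matrices the first column has no zero entry, and every other column has at most three nonzero entries.

\begin{theorem}\label{main}
Let $X$ and $X'$ be the blowups of two exceptional configurations. Every exact equivalence $\cA_X\to\cA_{X'}$ is isomorphic to $f_*\circ\mathbb{S}^m[s]$, for unique $m,s\in\mathbf{Z}$ and a unique isomorphism $f\colon X\to X'$ induced by an element of $\mathrm{PGL}_3$. There is no exact anti-equivalence between $\cA_X$ and $\cA_{X'}$.
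\end{theorem}
\begin{proof}
Let $\Phi$ be an equivalence or an anti-equivalence. By Corollary \ref{krah-cond} and Lemma \ref{match}, we may write $W_a\cong T^{t_a}U_a$. After composing with a power of $T$, assume $t_1=0$. Let $g$ and $g'$ be the truncated Euler matrices of $(W_a)$ and $(U_a)$.

Suppose $g_{ab}\ne0$. Then $t_b\le t_a$ by \eqref{order}. Since $K_0(\cA_X)=0$, we have $\chi(W_a,W_b)=0$. Also $\Hom^1(W_a,W_b)=0$. So for some $p\ge2$,
\[
0\ne\Hom^p(W_a,W_b)^\vee=\Hom^{2-p}(U_b,T^{t_a-t_b-1}U_a).
\]
Hence $t_a\le t_b+1$. Taking $b=1$ shows that every $t_a$ is $0$ or $1$. Let $J_0\ni1$ and $J_1$ be the corresponding sets of indices. Then $g$ and $g'$ agree on $J_0\times J_0$ and on $J_1\times J_1$.

\emph{Anti-equivalences.} Here $g'$ is, up to reordering, the transpose of a matrix from \eqref{table}. Suppose $J_0$ contains at least four of the indices $2,\dots,11$. Then column $1$ of $g'$ has diagonal entry $1$ and at least four entries $-2$. But the only row in the three matrices with several entries $-2$ is that of $u_{12}+u_{13}$, whose diagonal entry is $9$. So $J_1$ contains at least seven of these indices. It then contains $12$ and $13$, since $g_{12,b}$ and $g_{13,b}$ are nonzero for $2\le b\le11$. Thus $g'$ has two rows with at least seven nonzero entries, which is impossible.

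\emph{Equivalences.} Here $g'$ is, up to reordering, a matrix from \eqref{table}. Let $c$ index its column without zeros. By \eqref{order}, $t_c$ is maximal. If $J_1\ne\emptyset$, then $c\in J_1$, so $c\ne1$. Column $1$ of $g'$ then shows $|J_0|\le3$, and column $c$ of $g$ shows $|J_1|\le3$. This is absurd, so all $t_a$ vanish and $g=g'$.

Compare the first columns in \eqref{table}. The two configurations are both ordinary or both special, and $\Phi W_a\cong W'_{\sigma(a)}$ with $\sigma$ fixing $1$, $12$ and $13$. Renumber the points of $X'$ so that $\sigma$ is the identity.

Proposition \ref{extend} gives an extension $\tilde\Phi$ with $\tilde\Phi\cS_a\cong\cS_a'$. In the special case $\cL_{13}$ is the unique nonsplit extension of $\cO_C(C)$ by $\cO$. So in both cases $\tilde\Phi\cL_a\cong\cL'_a$ for all $a$. Now $\tilde\Phi$ commutes with $-\otimes\omega$, and modulo $K$ the classes $L_a$ are $H,E_1,\dots,E_{10},0,2H$. Therefore $\tilde\Phi$ takes $\cO$, $\cO(H)$, $\cO(2H)$ and $\cO(E_i)$ to their counterparts on $X'$. Taking cones and twisting, it does the same for $\cO_{E_i}(-1)$ and $\cO_{E_i}$.

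In particular $\tilde\Phi$ takes $\pi^*D^b(\PP^2)$ to $\pi'^*D^b(\PP^2)$. The resulting autoequivalence of $D^b(\PP^2)$ fixes $\cO$, so by \cite[Theorem 3.1]{BO} it is $\gamma_*$ for some $\gamma\in\mathrm{PGL}_3$. Passing to adjoints gives $\pi'_*\tilde\Phi\cong\gamma_*\pi_*$. Evaluating on $\cO_{E_i}$ gives $\gamma(x_i)=x_i'$, so $\gamma$ lifts to an isomorphism $f\colon X\to X'$.

The autoequivalence $f_*^{-1}\tilde\Phi$ fixes the skyscraper sheaves off $\bigcup E_i$, as these are pulled back from $\PP^2$. It permutes the skyscraper sheaves on $E_i$, as these are the cones of the nonzero maps $\cO_{E_i}(-1)\to\cO_{E_i}$. An equivalence taking skyscrapers to skyscrapers is the pushforward along the induced isomorphism followed by a line bundle twist \cite[Corollary 5.23]{Huy}. Here the isomorphism is generically the identity and $\cO$ is fixed. Thus $\tilde\Phi\cong f_*$, which proves existence.

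\emph{Uniqueness.} Suppose $X=X'$ and $f_*T^m[s]\cong\mathrm{id}$. By passing to inverses we may assume $m\ge0$. The functor $f_*$ permutes the $W_a$, so $T^{m+1}W[s]\cong TW$ for $W=\bigoplus W_a$. Proposition \ref{W}(c) gives $s=0$, and then (b) gives $m=0$. Now $f_*$ fixes each $W_a$, so $\gamma$ fixes each $x_i$. The fixed locus of a nontrivial element of $\mathrm{PGL}_3$ lies in the union of a line and a point. Since $|-K|=\emptyset$, it follows that $\gamma=1$.
\end{proof}

\begin{corollary}
For every exceptional configuration, the triangulated category $\cA_X$ determines the set $\{x_1,\dots,x_{10}\}$ up to projective equivalence. The group of isomorphism classes of its exact autoequivalences is $\mathbf{Z}^2\times G$, where $G\subset\mathrm{PGL}_3$ is the stabilizer of this set. The group $G$ is finite, and it is trivial for general points.
\end{corollary}
\begin{proof}
The Serre functor and the shift commute with all exact equivalences, and we have just seen that $G$ acts faithfully on the ten points.
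\end{proof}

\begin{remark}
Theorem \ref{main} shows that the projections of skyscraper sheaves studied in \cite{Mattoo} are intrinsic up to shifts and powers of $\mathbb{S}$. No generality of the points was used beyond the exceptionality of \eqref{krah}. We do not know whether an exceptional configuration with $|\Gamma|\ne\emptyset$ exists; the special case is included so that the theorem does not depend on the answer.
\end{remark}

\end{document}
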